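\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Cs}{\ensuremath{\mathrm{C}^\ast}}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\AG}{\mathbf A_\Gamma}
\newcommand{\Aalg}{\mathbf A_\Gamma^{\mathrm{alg}}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
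\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Simple reduced free products are selfless]{Simple reduced free products and graph products of \Cs-algebras are selfless}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a reduced free product of non-trivial \Cs-probability spaces is completely selfless if and only if it is simple, and we give a numerical criterion on the factors that decides when this happens. The states are only assumed to be GNS-faithful. The same is done for reduced graph products over graphs with connected complement. In particular, simple non-tracial reduced free products are purely infinite, as conjectured by Choda and Dykema. We also prove Dykema's conjecture that all tracial reduced free products have stable rank one.
\end{abstract}

\maketitle

\section*{Introduction}

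In a factor, the comparison of projections is governed by the trace or, in the absence of a trace, is trivial. The corresponding properties of a simple \Cs-algebra are strict comparison and pure infiniteness. They are not automatic, and they have been hard to verify outside the nuclear setting. Robert \cite{Rob25} isolated a single condition that accounts for both. It concerns \emph{\Cs-probability spaces} $(A,\omega)$, that is, unital \Cs-algebras with a GNS-faithful state.

\begin{definition*}[{see \cite{Rob25,Oz}}]
A \Cs-probability space $(A,\omega)$ with $A\neq\C$ is \emph{selfless} if, for some ultrafilter $\cU$, the diagonal map $A\to A^\cU$ extends from the first free factor to a state-preserving embedding of $(A,\omega)\star(A,\omega)$ into $(A^\cU,\omega^\cU)$. It is \emph{completely selfless} if this embedding can be chosen to induce a $*$-homomorphism $(A\star A)\otimes C\to(A\otimes C)^\cU$ of minimal tensor products for every \Cs-algebra $C$.
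\end{definition*}

A selfless \Cs-algebra is simple. It has a unique trace, strict comparison and stable rank one if $\omega$ is tracial, and it is purely infinite otherwise \cite{Rob25,Gould}. In the other direction, a simple unital algebra is selfless if it is purely infinite \cite{Oz}, or if it is infinite-dimensional and monotracial with strict comparison by its trace \cite{Rob26}.

After the work of Amrutam, Gao, Kunnawalkam Elayavalli and Patchell on group \Cs-algebras \cite{AGKP}, selflessness of reduced free products was studied under rapid decay assumptions in \cite{HKR}. Flores, Klisse, \'O Cobhthaigh and Pagliero \cite{FKOP} removed rapid decay using a criterion of Ozawa \cite{Oz}. They proved complete selflessness for free products satisfying Avitzour's condition \cite{Av}. They also proved it for graph products over graphs with connected complement and at least three vertices, provided each vertex algebra has a centred unitary in the centraliser of its state. Further amalgamated free products and graph products are treated in \cite{GKPT}. Klisse and Pagliero \cite{KP} covered free products in which one factor has a Haar unitary in its centraliser, as well as the simple Hecke \Cs-algebras of $\mathbb Z_2^{\star n}$.

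The natural question is whether \emph{every} simple reduced free product is selfless. It is posed in the survey \cite{KE}, which reports that forthcoming work of Gould, Hartglass and Robert settles the case of finite-dimensional factors. A related and older problem is to decide which reduced free products are simple; for finite-dimensional tracial factors this was done in \cite{Dy,Iv}. We solve both problems in general.

The answer involves two numbers attached to $(A,\omega)$. For an irreducible representation $\sigma$ of $A$, let $\delta_\sigma$ be the largest positive trace-class operator with $\Tr(\delta_\sigma\sigma(\,\cdot\,))\le\omega$. If $\delta_\sigma$ has rank $r$ with $1\le r<\infty$, and non-zero eigenvalues $\alpha_1,\dots,\alpha_r$, put
\[
\wt(\sigma):=(\alpha_1^{-1}+\dots+\alpha_r^{-1})^{-1}.
\]
With $\cH_\omega$ the GNS space and $\max\emptyset:=0$, define
\begin{align*}
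\theta(A,\omega)&:=\max\{\wt(\sigma)\mid \sigma\text{ is finite-dimensional and }\delta_\sigma\text{ is invertible}\},\\
\kappa(A,\omega)&:=\max\{\wt(\sigma)\mid \sigma\text{ does not vanish on }A\cap\cK(\cH_\omega)\}.
\end{align*}
For example, $\theta(C(X),\mu)$ is the mass of the largest atom of $\mu$, and $\theta(M_n,\mathrm{tr})=n^{-2}$. For a family $(A_v,\omega_v)_{v\in V}$ we abbreviate these numbers to $\theta_v$ and $\kappa_v$.

\begin{introtheorem}\label{A}
Let $(A_v,\omega_v)_{v\in V}$ be a family of at least two \Cs-probability spaces with $A_v\ne\C$ for all $v$. The following are equivalent for their reduced free product.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item It is completely selfless.
\item It is selfless.
\item It is simple.
\item $\sum_v(1-\theta_v)>1$ and, if $V$ is finite, $\sum_v(1-\kappa_v)\ge1$.
\end{enumerate}
If all the states are faithful, the second inequality in \textup{(iv)} follows from the first.
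\end{introtheorem}

For two factors, condition (iv) reads $\theta_1+\theta_2<1$ and $\kappa_1+\kappa_2\le1$. The second part of the next corollary is the conjecture of Choda and Dykema \cite{CD}, as formulated in \cite{Gould}.

\begin{introcorollary}\label{B}
Suppose that the reduced free product in Theorem~\ref{A} is simple.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item If all $\omega_v$ are tracial, it has a unique $2$-quasitracial state and strict comparison.
\item If some $\omega_v$ is not tracial, it is purely infinite.
\end{enumerate}
\end{introcorollary}

Theorem~\ref{A} is the edgeless case of a result on graph products. Let $\Gamma$ be a simplicial graph with vertex set $V$. For a finite set $S\subseteq V$, let $\cW_S(q)$ be the multivariate growth series of the right-angled Coxeter group generated by $S$; see Subsection~\ref{words}. Consider the following two obstructions.
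\begin{enumerate}[leftmargin=3em,label=(O\arabic*)]
\item All $\theta_v$ are positive, and $\cW_S\big((r(\theta_v^{-1}-1))_v\big)<\infty$ for all finite $S\subseteq V$ and all $0<r<1$.
\item $V$ is finite, all $\kappa_v$ are positive, and $\cW_V\big((\kappa_v^{-1}-1)_v\big)<\infty$.
\end{enumerate}

\begin{introtheorem}\label{C}
Let $\Gamma$ be a simplicial graph with at least two vertices and connected complement, and let $(A_v,\omega_v)_{v\in V}$ be \Cs-probability spaces with $A_v\neq\C$. The following are equivalent for the reduced graph product $(\AG,\omega)$.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item It is completely selfless.
\item It is selfless.
\item It is simple.
\item Neither \textup{(O1)} nor \textup{(O2)} holds.
\end{enumerate}
If all the states are faithful, then \textup{(O2)} implies \textup{(O1)}.
\end{introtheorem}

The ingredients of (iv) have appeared before. The weights $\wt(\sigma)$ govern the atomic summands of free products and graph products of von Neumann algebras \cite{Ueda,CJ}. Growth series decide the simplicity of right-angled Hecke \Cs-algebras \cite{Kl23}, and enter the simplicity results for graph products in \cite{Kl25}.

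Our construction also gives information in the non-simple case. For free products, the following statement was conjectured by Dykema \cite{Dy}; it was proved under Avitzour's condition in \cite{DHR}.

\begin{introtheorem}\label{D}
In the setting of Theorem~\ref{C}, suppose that all $\omega_v$ are tracial. Then $\AG$ has stable rank one, whether or not it is simple.
\end{introtheorem}

\subsection*{Outline of the main proofs}
Like \cite{FKOP}, we use walks in the complement graph to produce orthogonality relations on the Fock space, and in the tracial case we verify Ozawa's criterion. The difficulty is that the words attached to such walks are no longer unitary, and their norms may be unbounded.

The substitute for unitarity is Lemma~\ref{averaging}. For suitable words $y_i$ of length two, the iterates at $1$ of the map $X\mapsto\sum_i y_iXy_i^*$ converge \emph{in norm} to a non-zero element $c\in\AG$. If $\AG$ is simple, we can write $1=\sum_je_jce_j^*$. In the non-tracial case one word $y$ suffices, and pure infiniteness follows quickly. In the tracial case we obtain a finite family $(g_\alpha)$ with $\sum g_\alpha g_\alpha^*\approx1$. Ozawa's isometry is then approximated by sums
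\[
\sum_{\alpha,\beta}g_\alpha m_{\alpha\beta}\,\tilde a\,m_{\beta\alpha}^*g_\beta^*,
\]
where the $m_{\alpha\beta}$ are aperiodic words and $\tilde a$ is a triangular part of a fixed letter. The norms of the $m_{\alpha\beta}$ grow linearly, while the errors they multiply decay exponentially.

For the simplicity criterion, we show that a quotient by an ideal containing a non-compact operator is generated by commuting finite-dimensional algebras. This leads to (O1). Condition (O2) detects compact operators in $\AG$.

\subsection*{Structure of the article}
Section~\ref{prelim} fixes notation, and Section~\ref{walks} contains the basic estimates. Section~\ref{simple} characterises simplicity. Section~\ref{selfless} completes the proofs of the main results and ends with examples.

\section{Preliminaries and Notation}\label{prelim}

Inner products are linear in the second variable, and ideals are closed and two-sided. Throughout, $\Gamma$ and $(A_v,\omega_v)_{v\in V}$ are as in Theorem~\ref{C}.

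\subsection{Words and growth series}\label{words}
Call two vertices \emph{free} if they are adjacent in the complement $\Gamma^c$. Let $W$ be the right-angled Coxeter group of $\Gamma$, and let $W_S$ be the subgroup generated by $S\subseteq V$. We recall some standard facts; see \cite{Davis,CF}.

Two reduced expressions of $\bw\in W$ differ by interchanges of neighbouring commuting letters. Hence the $k$-th occurrence of a vertex in $\bw$ is well defined, and so is the order of two occurrences of equal or free vertices. A vertex is \emph{initial} (\emph{terminal}) in $\bw$ if some reduced expression begins (ends) with it. Two free vertices are never both initial or both terminal. We call a product $\bu\bw$ \emph{reduced}, and $\bu$ a \emph{prefix} of it, if $|\bu\bw|=|\bu|+|\bw|$. This happens exactly when no terminal vertex of $\bu$ is initial in $\bw$. A \emph{walk} will always mean a walk in $\Gamma^c$. It is a reduced word with a unique reduced expression.

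For $q\in[0,\infty)^V$ and a reduced expression $\bw=v_1\cdots v_n$, put $q_\bw:=q_{v_1}\cdots q_{v_n}$. For finite $S$, put $\cW_S(q):=\sum_{\bw\in W_S}q_\bw$. If this sum is finite, inclusion--exclusion over the initial vertices gives
\begin{equation}\label{growth}
\frac1{\cW_S(q)}=\sum_{C}(-1)^{\#C}\prod_{v\in C}\frac{q_v}{1+q_v},
\end{equation}
where $C$ runs over the cliques of $\Gamma$ contained in $S$, including the empty one.

\subsection{Reduced graph products}
Let $(\cH_v,\xi_v)$ be the GNS space of $\omega_v$, and put $\cH_v^\circ:=\cH_v\ominus\C\xi_v$ and $A_v^\circ:=\ker\omega_v$. The Fock space is $\cH=\bigoplus_{\bw\in W}\cH_\bw^\circ$, where $\cH_e^\circ=\C\Omega$ and $\cH^\circ_{v_1\cdots v_n}=\cH_{v_1}^\circ\otimes\dots\otimes\cH_{v_n}^\circ$. The spaces for different reduced expressions are identified by matching occurrences. A vector in $\cH_\bw^\circ$ is \emph{homogeneous of type} $\bw$.

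As in \cite{Has,Kl25}, let $Q_v$ be the projection onto the words in which $v$ is initial. Then $\cH\cong\cH_v\otimes Q_v^\perp\cH$, and $\cB(\cH_v)$ acts on the first factor. Under this action $Q_v^\perp$ is the projection onto $\C\xi_v$. The $Q_v$ commute, and $Q_uQ_v=0$ for free $u,v$. The actions of $\cB(\cH_u)$ and $\cB(\cH_v)$ commute when $u,v$ are adjacent in $\Gamma$.

The $A_v$ generate a $*$-algebra $\Aalg\subseteq\cB(\cH)$ whose closure is $\AG$, and $\omega$ is the vector state of $\Omega$. The pair $(\AG,\omega)$ is determined by the commutation relations, GNS-faithfulness, and the vanishing of $\omega$ on reduced operators \cite[Proposition 2.12]{CF}. The state $\omega$ is tracial if and only if all $\omega_v$ are. We write $\mathbf A_S^{\le R}$ for the span of products of at most $R$ elements of $\bigcup_{v\in S}A_v$.

A \emph{reduced operator of type} $\bu=v_1\cdots v_n$ is a product $x=a_1\cdots a_n$ with $a_i\in A_{v_i}^\circ$, the expression for $\bu$ being reduced. It satisfies $x\eta=x\Omega\otimes\eta$ whenever $\eta\in\cH_\bw^\circ$ and $\bu\bw$ is reduced. If $\bu$ is a walk from $s$ to $t$, we call $x$ a \emph{walk operator from $s$ to $t$}. In that case
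\begin{equation}\label{create}
x\eta=x\Omega\otimes\eta\in Q_s\cH\qquad\text{for all }\eta\in Q_t^\perp\cH.
\end{equation}
It is \emph{normalised} if $\|a_i\Omega\|=1$ for all $i$.

\subsection{Weights}\label{weights}
Let $(A,\omega)$ be a \Cs-probability space with cyclic vector $\xi$. The operator $\delta_\sigma$ is the density of $\omega$ on the summand of $A^{**}$ belonging to $\sigma$. Thus $\sum_\sigma\Tr\delta_\sigma\le1$, the sum being over equivalence classes, and the maxima defining $\theta$ and $\kappa$ are attained. If $A\ne\C$, then $\omega$ is not a character, so $\theta(A,\omega)<1$.

The ideal $A\cap\cK(\cH_\omega)$ is a direct sum of elementary algebras, each acting with finite multiplicity. The representations in the definition of $\kappa$ correspond to these summands, and the rank of $\delta_\sigma$ is the multiplicity. If $\omega$ is faithful, these $\delta_\sigma$ are injective, so $\kappa(A,\omega)\le\theta(A,\omega)$.

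A finite-dimensional irreducible $\sigma$ has invertible $\delta_\sigma$ if and only if $\|\sigma(a)\|\le C\|a\xi\|$ for some constant $C$ and all $a$. We then call $\sigma$ \emph{$L^2$-bounded}, and also write $\sigma$ for the continuous extension of $a\xi\mapsto\sigma(a)$ to $\cH_\omega$. Let $e_{jk}\in A^{**}$ be matrix units for the summand of $\sigma$ that diagonalise $\delta_\sigma$. The vectors $\alpha_k^{-1/2}e_{jk}\xi$ are orthonormal, $\sigma$ maps them to $\alpha_k^{-1/2}e_{jk}$, and $\sigma$ vanishes on their orthogonal complement. So for every orthonormal basis $(\zeta)$ of $\cH_\omega$,
\begin{equation}\label{basis}
\sum_\zeta\sigma(\zeta)\sigma(\zeta)^*=\wt(\sigma)^{-1}1.
\end{equation}

Now let $\sigma_v$ be $L^2$-bounded representations of the $A_v$ with commuting ranges, and put $q_v:=\wt(\sigma_v)^{-1}-1$. Define $\pi(\zeta_1\otimes\dots\otimes\zeta_n):=\sigma_{v_1}(\zeta_1)\cdots\sigma_{v_n}(\zeta_n)$ on $\cH^\circ_{v_1\cdots v_n}$. Since $\sigma_v(\xi_v)=1$, iterating \eqref{basis} gives
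\begin{equation}\label{wordbasis}
\sum_\zeta\pi(\zeta)\pi(\zeta)^*=q_\bw1
\end{equation}
for every orthonormal basis $(\zeta)$ of $\cH_\bw^\circ$.

\subsection{Two results of Ozawa}
We use the following form of \cite[Theorems 3 and 13]{Oz}.

\begin{theorem}[Ozawa]\label{ozawa}
The pair $(\AG,\omega)$ is completely selfless in each of the following cases.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item $\AG$ is simple and purely infinite.
\item There are an ultrafilter $\cU$ and $T\in\cB(\cH)^\cU$ with $T+T^*\in\AG^\cU$ such that $T^*dT=\omega(d)1$ and $\omega^\cU(d^*TT^*d)=0$ for all $d\in\AG$.
\end{enumerate}
\end{theorem}

\section{Walk operators and averaging}\label{walks}

Call the graph product \emph{elementary} if $\#V=2$ and both spaces $\cH_v$ have dimension two. In this section we assume that it is not elementary. Then either some vertex is free from two others, or some $\cH_v^\circ$ has dimension at least two. So we can fix a vertex $s$, vertices $t_0,t_1$ free from $s$ (possibly equal), and elements
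\[
a=a^*\in A_s^\circ,\qquad b_0\in A_{t_0}^\circ,\qquad b_1\in A_{t_1}^\circ
\]
such that $\|a\Omega\|=1$ and $b_0\Omega,b_1\Omega$ are orthonormal. Put $z_i:=ab_i$. For a binary word $w=i_1\dots i_\ell$, put $z_w:=z_{i_1}\cdots z_{i_\ell}$.

\subsection{Aperiodic words}

\begin{lemma}\label{local}
Let $x\in A_v$, $\zeta\in\cH_\bu^\circ$ and $\eta\in\cH_\bw^\circ$, with $\bu\bw$ reduced. Suppose that $v$ is not initial in $\bw$, or that $\bu$ contains a vertex equal to or free from $v$. Then $(v\bu)\bw$ is reduced and $x(\zeta\otimes\eta)=x\zeta\otimes\eta$.
\end{lemma}

\begin{proof}
Under either assumption, $v$ is initial in $\bu\bw$ if and only if it is initial in $\bu$. Both claims follow from this and the definition of the action of $A_v$.
\end{proof}

The next lemma is a version without unitaries of the orthogonality relations in \cite{FKOP}. The choice of words is adapted from there.

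\begin{lemma}\label{markers}
Let $S\subseteq V$ be finite and $t\in V$. There is a normalised walk operator $y$ from $s$ to $t$ with the following property. For all $R,n\ge1$ there are binary words $w_1,\dots,w_n$, of length between $3R$ and $3R+\log_2n+1$, such that the operators $m_i:=z_{w_i}y$ satisfy
\[
Q_t^\perp m_i^*dm_jQ_t^\perp=\delta_{ij}\,\omega(m_1^*dm_1)\,Q_t^\perp\qquad\text{for all }d\in\mathbf A_S^{\le R}.
\]
\end{lemma}

\begin{proof}
Enlarge $S$ to contain $s,t_0,t_1$, and choose $y$ so that its walk visits all of $S$. Choose distinct binary words $\nu_1,\dots,\nu_n$ of a common length at most $2R+\log_2n+1$, all beginning with $0^R1^R$. Put $w_i:=0^R\nu_i$, and let the walk $\bg_i$ be the type of $z_{\nu_i}y$.

Let $\eta,\eta'\in Q_t^\perp\cH$ be homogeneous of types $\bw,\bw'$. Put $\chi:=z_{\nu_j}y\Omega\otimes\eta$ and $\chi':=z_{\nu_i}y\Omega\otimes\eta'$, so that $m_j\eta=z_0^R\Omega\otimes\chi$ and $m_i\eta'=z_0^R\Omega\otimes\chi'$. As $\bg_j$ visits all of $S$, the only vertex of $S$ initial in $\bg_j\bw$ is $s$. The type of $z_0^R\Omega$ contains $s$ exactly $R$ times, and each letter of $d$ changes this number by at most one. Hence Lemma~\ref{local} applies to each letter in turn, and
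\[
dm_j\eta=dz_0^R\Omega\otimes\chi.
\]
Here $dz_0^R\Omega$ is a sum of vectors $\zeta\in\cH_\bu^\circ$, where $\bu\in W_S$ contains $s$ some number $p\le 2R$ of times. We claim that for each of them
\begin{equation}\label{overlap}
\langle z_0^R\Omega\otimes\chi',\zeta\otimes\chi\rangle=\delta_{ij}\langle z_0^R\Omega,\zeta\rangle\langle\eta',\eta\rangle.
\end{equation}
This is clear if $i=j$, $\bu=(st_0)^R$ and $\bw=\bw'$, and in all other cases the right-hand side vanishes. So assume that the left-hand side is non-zero. Then $(st_0)^R\bg_i\bw'=\bu\bg_j\bw$.

Consider the tensor factors belonging to $t_0$ or $t_1$ that lie between the $k$-th and $(k+1)$-st occurrences of $s$. In the first vector, for $k=R+l$ with $1\le l\le|\nu_i|$, there is exactly one, namely $b_{\nu_i(l)}\Omega$. In the second vector, for $k=p+l'$ with $1\le l'\le|\nu_j|$, it is $b_{\nu_j(l')}\Omega$. Therefore $\nu_i(l)=\nu_j(l')$ whenever $R+l=p+l'$. The initial block $0^R1^R$ excludes $1\le|p-R|\le R$. Thus $p=R$ and $i=j$.

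The two copies of $\bg_i$ now begin at the same occurrence of $s$. Each later letter of a walk is the first occurrence of its vertex after the preceding letter. By induction, the two copies occupy the same occurrences. Since $\bg_i$ visits all of $S$, the prefixes $\bu$ and $(st_0)^R$ contain each vertex equally often. They therefore consist of the same occurrences and are equal. It follows that $\bw=\bw'$, which proves \eqref{overlap}.

Summing over $\zeta$ gives the lemma with the scalar $\omega(z_0^{*R}dz_0^R)$. Evaluation at $\Omega$ identifies this scalar with $\omega(m_1^*dm_1)$.
\end{proof}

\subsection{Compressing non-compact elements}

\begin{proposition}\label{excision}
Let $d\in\AG$ be positive and not compact, let $t\in V$, and let $n\ge1$. Then there are $x_1,\dots,x_n\in\AG$ with
\[
\big[Q_t^\perp x_i^*dx_jQ_t^\perp\big]_{i,j}\ge1_n\otimes Q_t^\perp.
\]
If $V$ is infinite, then $\AG$ contains no non-zero compact operator.
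\end{proposition}

\begin{proof}
We first find $\gamma>0$, depending only on $d$, with the following property. For each $d_0\in\Aalg$ there are a vertex $v$ and a unit vector $\xi$, supported on words in which $v$ is not terminal, such that
\begin{equation}\label{stable}
\langle\xi,d\xi\rangle\ge\gamma\qquad\text{and}\qquad d_0(\xi\otimes\eta)=d_0\xi\otimes\eta
\end{equation}
for every homogeneous $\eta$ whose type is a walk starting at $v$.

\emph{Case 1: $V$ is infinite.} Here we only use $d\neq0$, and we take $\gamma:=\|d\|/2$. Choose a finite set $S$ such that $d_0\in\mathbf A_S^{\le R}$ for some $R$, and such that some unit vector $\xi$ supported on $W_S$ has $\langle\xi,d\xi\rangle\ge\gamma$. Any $v\notin S$ works, by Lemma~\ref{local}. If $\|d-d_0\|<\gamma/4$, we get $\langle\xi\otimes\eta,d(\xi\otimes\eta)\rangle\ge\gamma/2$ for unit vectors $\eta$ of arbitrary length. So $d$ is not compact, which proves the last assertion.

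\emph{Case 2: $V$ is finite.} Take $\gamma:=\|d\|_{\mathrm{ess}}/(3\#V)$. Write $d_0$ as a linear combination of products of at most $R$ elements from finite self-adjoint sets $F_u\subseteq A_u$. Let $L_{u,k}\subseteq\cH_u$ be spanned by the vectors obtained by applying at most $k$ elements of $F_u$ to $\xi_u$. Let $G_{u,k}$ be the projection onto the span of the elementary tensors that have at most $k$ factors belonging to $u$, all lying in $L_{u,k}$.

These projections commute and preserve types, and $\prod_uG_{u,R}$ has finite rank. Each element of $\bigcup_{u'}F_{u'}$ maps $G_{u,k}\cH$ into $G_{u,k+1}\cH$. By self-adjointness of these sets, it maps $G_{u,k+1}^\perp\cH$ into $G_{u,k}^\perp\cH$.

Let $Q_u'$ be the projection onto the words in which $u$ is terminal. The $2\#V$ projections $G_{u,R}^\perp(1-Q_u')$ and $G_{u,R}^\perp Q_u'$ have sum at least $1-\prod_uG_{u,R}$. So one of them, say $p$, satisfies $\|pdp\|\ge\|d\|_{\mathrm{ess}}/(2\#V)$. Choose a unit vector $\xi\in p\cH$ with $\langle\xi,d\xi\rangle\ge\gamma$. Take $v:=u$ if $p$ is of the first kind, and take $v$ free from $u$ otherwise. As the letters of a monomial of $d_0$ are applied to $\xi$, the vector stays in $G_{u,0}^\perp\cH$, which is spanned by words containing $u$. Thus Lemma~\ref{local} gives \eqref{stable}.

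\smallskip
Now choose a self-adjoint $d_0$ with $\|d-d_0\|<\gamma/4$, and let $v,\xi$ be as above. Approximate $\xi$ by a unit vector $x\Omega$, where $x$ is a linear combination of $1$ and reduced operators in whose types $v$ is not terminal. If the approximation is good enough, then
\[
\langle x\Omega\otimes\eta,d_0(x\Omega\otimes\eta)\rangle\ge\gamma/2
\]
for all unit vectors $\eta$ as in \eqref{stable}. Let $x'$ be a normalised walk operator from $v$ to $t_0$. Apply Lemma~\ref{markers} with $S,R$ so large that $\mathbf A_S^{\le R}$ contains $(xx')^*xx'$ and $(xx')^*d_0xx'$. Put $x_i:=xx'm_i$. Since $x_i\Omega=x\Omega\otimes x'm_i\Omega$, we obtain
\[
\big[Q_t^\perp x_i^*x_jQ_t^\perp\big]=1_n\otimes Q_t^\perp,\qquad\big[Q_t^\perp x_i^*d_0x_jQ_t^\perp\big]\ge\tfrac\gamma2\,1_n\otimes Q_t^\perp.
\]
The second inequality therefore holds for $d$ with $\gamma/4$ in place of $\gamma/2$. Rescaling the $x_i$ finishes the proof.
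\end{proof}

\subsection{Convergence of averages}

\begin{lemma}\label{averaging}
Let $Q\in\cB(\cH)$ be a projection, let $y_1,\dots,y_N\in\AG$, and put $\Psi(X):=\sum_iy_iXy_i^*$. Assume that for some $0<\lambda<1$,
\[
Q^\perp y_iQ=0\ \text{ for all }i,\qquad\|\Psi(Q)\|\le\lambda^2,\qquad Q^\perp\Psi(1)Q^\perp=Q^\perp.
\]
Then $\Psi^\ell(1)$ converges in norm to a positive element $c\in\AG$ with $Q^\perp cQ^\perp=Q^\perp$. Moreover, there is a constant $C$ such that
\[
\Big\|\sum_{|w|=\ell}y_wX_wy_w^*\Big\|\le C\lambda^\ell\max_w\|X_w\|
\]
for all $\ell$ and all $X_w\in\cB(\cH)$ with $Q^\perp X_wQ^\perp=0$. Here $y_w:=y_{i_1}\cdots y_{i_\ell}$ for $w=i_1\dots i_\ell$.
\end{lemma}

\begin{proof}
We have $\Psi(Q)=Q\Psi(Q)Q\le\lambda^2Q$, so $\|\Psi^\ell(Q)\|\le\lambda^{2\ell}$. Write $X_w=QX_w+Q^\perp X_wQ$. The rows $(y_wQ)_w$ and $(y_w)_w$ have norms $\|\Psi^\ell(Q)\|^{1/2}$ and $\|\Psi^\ell(1)\|^{1/2}$. Hence
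\[
\Big\|\sum_{|w|=\ell}y_wX_wy_w^*\Big\|\le2\lambda^\ell\|\Psi^\ell(1)\|^{1/2}\max_w\|X_w\|.
\]
Taking $X_w=\Psi(1)-1$ gives $\|\Psi^{\ell+1}(1)-\Psi^\ell(1)\|\le C'\lambda^\ell(1+\|\Psi^\ell(1)\|)$ for a constant $C'$. Since $\prod_\ell(1+C'\lambda^\ell)<\infty$, the sequence $\Psi^\ell(1)$ is bounded, and therefore Cauchy. This also proves the stated estimate.

Finally, $Q^\perp y_i=Q^\perp y_iQ^\perp$, so $Q^\perp\Psi(X)Q^\perp$ depends only on $Q^\perp XQ^\perp$. By induction, $Q^\perp\Psi^\ell(1)Q^\perp=Q^\perp$ for all $\ell$.
\end{proof}

\section{Simplicity of graph product \texorpdfstring{\Cs}{C*}-algebras}\label{simple}

In this section we prove the equivalence of (iii) and (iv) in Theorem~\ref{C}.

\begin{theorem}\label{simplicity}
The algebra $\AG$ is simple if and only if neither \textup{(O1)} nor \textup{(O2)} holds. If $\AG$ is simple, it is not elementary.
\end{theorem}

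\subsection{Quotients}
The first step is a spectral radius argument, of the kind familiar from Haagerup-type inequalities.

\begin{proposition}\label{O1}
If \textup{(O1)} holds, then $\AG$ is not simple.
\end{proposition}

\begin{proof}
Choose $\sigma_v$ attaining $\theta_v$, and put $q_v:=\theta_v^{-1}-1$. The $\sigma_v$ define a $*$-homomorphism $\pi$ into $\bigotimes_v\sigma_v(A_v)$, on the universal $*$-algebra generated by the $A_v$ subject to the commutation relations of $\Gamma$. Let $x$ be a linear combination of products of at most $R$ letters from a finite set $S$ of vertices, and let $\|x\|$ be its norm on $\cH$. By \eqref{wordbasis} and the Cauchy--Schwarz inequality, for $0<r<1$,
\[
\|\pi(x)\|^2\le\|x\Omega\|^2\sum_{\bw\in W_S,\ |\bw|\le R}q_\bw\le r^{-R}\cW_S(rq)\|x\|^2.
\]
Apply this to $(x^*x)^k$, let $k\to\infty$, and then let $r\to1$. This gives $\|\pi(x)\|\le\|x\|$, so $\pi$ defines a unital $*$-homomorphism on $\AG$. It is not injective, because $A_u$ and $A_v$ do not commute in $\AG$ when $u,v$ are free.
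\end{proof}

The next lemma holds for every graph product, including those with trivial vertex algebras.

\begin{lemma}\label{pair}
Let $u,v$ be free vertices. Let $\Phi$ be a unital completely positive map from $\cB(\cH)$ to the operators on a Hilbert space, whose restriction $\pi$ to $\Cs(A_u,A_v)$ is multiplicative. Assume that $p_u:=\Phi(Q_u^\perp)$ and $p_v:=\Phi(Q_v^\perp)$ are invertible.
\begin{enumerate}[leftmargin=*,label=\textup{(\roman*)}]
\item The algebras $\pi(A_u)$ and $\pi(A_v)$ are finite-dimensional, and their irreducible representations are $L^2$-bounded representations of $A_u$ and $A_v$.
\item If $\pi(A_u)$ and $\pi(A_v)$ do not commute, then $A_u\cong A_v\cong\C^2$ and $\Phi(Q_u^\perp Q_v^\perp)$ is not invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $x\in A_u$ we have $\pi(x)p_u\pi(x)^*=\Phi(xQ_u^\perp x^*)\le\|x\xi_u\|^2$. Hence $\|\pi(x)\|\le C\|x\xi_u\|$ for some $C$. Any $n$ pairwise orthogonal positive elements of norm one in $\pi(A_u)$ lift to pairwise orthogonal positive contractions $x_i$. Then $n\le C^2\sum_i\omega_u(x_i^2)\le C^2$. So $\pi(A_u)$ is finite-dimensional, and (i) follows.

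(ii) Let $\varepsilon\ge0$ be the minimum of the spectrum of $\Phi(Q_u^\perp Q_v^\perp)$. Since $Q_uQ_v=0$, we have $p_u+p_v\ge1+\varepsilon$. Choose an irreducible representation of the range of $\pi$ in which the two algebras do not commute, and compose $\Phi$ with a unital completely positive extension of it. This preserves the lower bounds on $p_u$, $p_v$ and $p_u+p_v$. We may thus assume that $k_u:=\dim\pi(A_u)$ and $k_v:=\dim\pi(A_v)$ are both at least $2$.

Let $m_u>0$ and $M_u$ be the minimum and maximum of the spectrum of $p_u$. Index the simple summands of $\pi(A_u)$ by $i$. Denote their sizes by $n_i$, their units by $1_i$, and their densities by $\delta_i$. Let $\alpha_{ik}$ be the eigenvalues of $\delta_i$, and let $e^i_{jk}$ be diagonalising matrix units. For $\zeta\in\cH_u$, the image under $\Phi$ of the rank-one operator $\zeta\langle\zeta,\cdot\,\rangle\in\cB(\cH_u)$ is $\pi(\zeta)p_u\pi(\zeta)^*$. Indeed, this holds on $A_u\xi_u$ and extends by continuity. Summing over the orthonormal vectors of Subsection~\ref{weights} gives
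\[
\sum_{i,j,k}\alpha_{ik}^{-1}e^i_{jk}\,p_u\,e^i_{kj}\le1.
\]
For $p':=p_u-m_u\ge0$ this becomes
\[
\sum_{i,j,k}\alpha_{ik}^{-1}e^i_{jk}\,p'\,e^i_{kj}\le\sum_i(1-m_u\Tr\delta_i^{-1})1_i.
\]
Compressing by $e^i_{kk}$ yields $\|e^i_{kk}p'e^i_{kk}\|\le\alpha_{ik}(1-m_u\Tr\delta_i^{-1})$. Put $\beta_u:=\sum_i\Tr\delta_i\le1$. Using $\Tr\delta_i\cdot\Tr\delta_i^{-1}\ge n_i^2$, we obtain
\[
M_u-m_u=\|p'\|\le\sum_{i,k}\|e^i_{kk}p'e^i_{kk}\|\le\beta_u-k_um_u.
\]
Also $M_u\ge1+\varepsilon-m_v$, so $(k_u-1)m_u+\varepsilon+(1-\beta_u)\le m_v$. Adding the same inequality with $u$ and $v$ interchanged gives
\[
(k_u-2)m_u+(k_v-2)m_v+2\varepsilon+(1-\beta_u)+(1-\beta_v)\le0.
\]
Hence $k_u=k_v=2$, $\varepsilon=0$ and $\beta_u=\beta_v=1$. The last equalities say that $\omega_u$ and $\omega_v$ factor through $\pi$. By GNS-faithfulness, $\pi$ is injective on $A_u$ and on $A_v$.
\end{proof}

\begin{proposition}\label{quotient}
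Assume that $\AG$ is not elementary, and let $I$ be a proper ideal containing a non-compact operator. Then the images of the $A_v$ in $\AG/I$ are finite-dimensional and commute pairwise, and \textup{(O1)} holds.
\end{proposition}

\begin{proof}
Let $\pi$ be a unital representation of $\AG$ vanishing on $I$, and extend it to a unital completely positive map $\Phi$ on $\cB(\cH)$. Fix $t\in V$. Proposition~\ref{excision} gives $d\in I_+$ with $Q_t^\perp dQ_t^\perp\ge Q_t^\perp$. Work in a Stinespring dilation of $\Phi$. A vector $\xi$ in the space of $\pi$ satisfies $d^{1/2}\xi=0$, so
\[
\|Q_t^\perp\xi\|\le\|d^{1/2}Q_t^\perp\xi\|=\|d^{1/2}Q_t\xi\|\le\|d\|^{1/2}\|Q_t\xi\|.
\]
Thus $\Phi(Q_t)$ is invertible for every $t$. So is $\Phi(Q_t^\perp)$, because $Q_t^\perp\ge Q_{t'}$ for $t'$ free from $t$.

Suppose that $\#V\ge3$, and let $u,v$ be free. We claim that $\Phi(Q_u^\perp Q_v^\perp)$ is invertible. By connectedness, a third vertex $t$ is free from one of them, say from $v$. For $x\in A_t^\circ$ we have $Q_vx=Q_vxQ_t$, and hence $Q_vx=Q_vxQ_v^\perp$. We also have $Q_vx=Q_vxQ_u^\perp$. If $t$ is free from $u$, this follows from $Q_t\le Q_u^\perp$. Otherwise it follows because $x$ commutes with $Q_u^\perp\ge Q_v$. Therefore
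\[
x^*Q_vx\le\|x\|^2Q_u^\perp Q_v^\perp.
\]
As $\omega_t$ is not a character, the hyperplane $A_t^\circ$ is not a left ideal, so it generates $A_t$ as a left ideal. Thus $\sum_jx_j^*x_j\ge1$ for some $x_1,\dots,x_k\in A_t^\circ$. Then $\Phi(\sum_jx_j^*Q_vx_j)$ is invertible, and the claim follows.

If $\#V=2$, the vertex algebras are not both $\C^2$. In either case, Lemma~\ref{pair} shows that the $\pi(A_v)$ are finite-dimensional and commute pairwise. Taking $\pi$ faithful on $\AG/I$ proves the first assertion.

Now take $\pi$ irreducible. Then $\pi(A_v)$ has trivial centre, so $\pi|_{A_v}$ is a multiple of an $L^2$-bounded irreducible representation $\sigma_v$. In particular $\theta_v>0$, and $q_v:=\wt(\sigma_v)^{-1}-1\ge\theta_v^{-1}-1>0$.

Fix $t\in V$ and $\varepsilon>0$ with $\Phi(Q_t^\perp)\ge\varepsilon$. Let $X_n$ be the set of words of length $n$ whose only terminal vertex is $t$. Any word has at most one prefix in $X_n$. Indeed, such a prefix consists of an occurrence of $t$ together with all letters that precede it in every reduced expression, and these prefixes increase strictly with the occurrence.

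For $\bw\in X_n$ and $\zeta\in\cH_\bw^\circ$, define $L_\zeta\eta:=\zeta\otimes Q_t^\perp\eta$. We have $L_{x\Omega}=xQ_t^\perp$ for reduced operators $x$ of type $\bw$. By linearity and continuity, $\Phi(L_\zeta L_\zeta^*)=\pi(\zeta)\Phi(Q_t^\perp)\pi(\zeta)^*$. As $\zeta$ runs over orthonormal bases of the spaces $\cH_\bw^\circ$ with $\bw\in X_n$, the operators $L_\zeta L_\zeta^*$ are pairwise orthogonal projections. So \eqref{wordbasis} gives
\[
\sum_{\bw\in X_n}q_\bw\le\varepsilon^{-1}\qquad\text{for all }n.
\]

Given a finite set $S$, choose walks $\bg,\bg'$ that visit all of $S$, end at $t$, and start at two free vertices. For $\bw\in W_S$, one of $\bw\bg$ and $\bw\bg'$ is reduced, and it has $t$ as its only terminal vertex. Hence
\[
\sum_{\bw\in W_S,\ |\bw|=n}q_\bw\le\varepsilon^{-1}(q_\bg^{-1}+q_{\bg'}^{-1})\qquad\text{for all }n,
\]
which implies (O1).
\end{proof}

\subsection{Compact operators}

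\begin{proposition}\label{O2}
The algebra $\AG$ contains a non-zero compact operator on $\cH$ if and only if \textup{(O2)} holds.
\end{proposition}

\begin{proof}
\emph{Sufficiency.} Choose $\sigma_v$ attaining $\kappa_v$, and put $q_v:=\kappa_v^{-1}-1$. Let $\alpha_{v,1},\dots,\alpha_{v,r_v}$ be the non-zero eigenvalues of $\delta_{\sigma_v}$. Let $e^v_{jk}\in A_v\cap\cK(\cH_v)$, for $j,k\le r_v$, be the corresponding matrix units, and put $f_v:=\sum_ke^v_{kk}$. The vectors $\alpha_{v,k}^{-1/2}e^v_{jk}\xi_v$ form an orthonormal basis of $f_v\cH_v$. In particular,
\begin{equation}\label{jones}
\sum_k\alpha_{v,k}^{-1}e^v_{1k}Q_v^\perp e^v_{k1}=e^v_{11}.
\end{equation}

If $r_v\ge2$, then $q_v\ge3$. Since $\cW_V(q)<\infty$, no two such vertices are free, so they form a clique $C_0$. For multi-indices $\mathbf j,\mathbf k$, the products $e_{\mathbf{jk}}:=\prod_{v\in C_0}e^v_{j_vk_v}$ are matrix units of an algebra $N$ with unit $f$. (If $C_0=\emptyset$, then $N=\C1$.) Put
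\[
h:=1-f+\sum_{u\notin C_0}\sum_{\mathbf j,\mathbf k}e_{\mathbf{kj}}(1-f_u)e_{\mathbf{jk}}\in(\AG)_+.
\]
In any representation, $\ker h$ is the largest $N$-invariant subspace on which every $f_v$ acts as the identity. We show that $h$ has non-zero kernel in $\cH$ and is invertible modulo $\cK(\cH)$. Then $0$ is isolated in its spectrum, and its kernel projection is a non-zero compact element of $\AG$.

Let $E^v_{jk}$ be the standard matrix units of $M_{r_v}$, and put
\[
\eta_v:=\sum_{j,k}\alpha_{v,k}^{-1}\,e^v_{jk}\xi_v\otimes E^v_{kj}\in\cH_v\otimes M_{r_v}.
\]
Then $\eta_v=\xi_v\otimes1+\eta_v^\circ$ with $\eta_v^\circ\in\cH_v^\circ\otimes M_{r_v}$. For the $M_{r_v}$-valued inner product, $\langle\eta_v^\circ,\eta_v^\circ\rangle=q_v1$. For $\bw=v_1\cdots v_n$, define $\eta_\bw\in\cH_\bw^\circ\otimes\bigotimes_vM_{r_v}$ from $\eta^\circ_{v_1},\dots,\eta^\circ_{v_n}$ by tensoring the vector parts in this order and multiplying the matrix parts in the opposite order. Put $\eta_e:=\Omega\otimes1$. Then $\langle\eta_\bw,\eta_\bw\rangle=q_\bw1$, so $\Xi:=\sum_\bw\eta_\bw$ converges and is non-zero.

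Let $\Xi_v$ be the sum over those $\bw$ in which $v$ is not initial. In the decomposition $\cH=\cH_v\otimes Q_v^\perp\cH$,
\[
\Xi=\sum_{j,k}\alpha_{v,k}^{-1}e^v_{jk}\xi_v\otimes\Xi_vE^v_{kj}.
\]
It follows that $e^v_{jk}\Xi=\Xi E^v_{jk}$ for all $v,j,k$. So the matrix entries of $\Xi$ span a non-zero subspace of $\ker h$.

Suppose that $h$ is not invertible modulo $\cK(\cH)$. Then $\ker h\neq0$ in some representation of $\cB(\cH)$ that vanishes on $\cK(\cH)$. Choose a unit vector $\xi\in e_{\mathbf{11}}\ker h$ there, and define a state by
\[
\rho(X):=\sum_{\mathbf k}\Big(\prod_{v\in C_0}\frac{\kappa_v}{\alpha_{v,k_v}}\Big)\langle e_{\mathbf{k1}}\xi,Xe_{\mathbf{k1}}\xi\rangle.
\]
We claim that $\rho(\prod_{v\in C}Q_v^\perp)=\prod_{v\in C}\kappa_v$ for every clique $C$. For $v\in C\setminus C_0$, the projection $f_v$ fixes the vectors $e_{\mathbf{k1}}\xi$ and commutes with the other factors. Moreover $f_vQ_v^\perp f_v=\kappa_vf_v$ by \eqref{jones}, so this factor can be replaced by $\kappa_v$. For the remaining factors, use \eqref{jones} and the fact that $C_0$ is a clique. This proves the claim.

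Consequently $\rho(\prod_{v\in C}Q_v)=\prod_{v\in C}(1-\kappa_v)$ for all cliques $C$. The projection onto $\C\Omega$ is
\[
P_\Omega=\prod_{v\in V}Q_v^\perp=\sum_C(-1)^{\#C}\prod_{v\in C}Q_v.
\]
Since $1-\kappa_v=q_v/(1+q_v)$, formula \eqref{growth} gives $\rho(P_\Omega)=\cW_V(q)^{-1}>0$. This is impossible, as $P_\Omega$ is compact.

\smallskip
\emph{Necessity.} By Proposition~\ref{excision}, $V$ is finite. Fix an elementary summand of $\AG\cap\cK(\cH)$, and let $z$ be the projection onto its essential subspace. Then $z$ is central in the commutant $\AG'$, and $z\AG'$ is a matrix algebra.

Let $\rho_v$ be the action of $\cB(\cH_v)$ on the right end of words. For $u\ne v$, it commutes with the left action of $\cB(\cH_u)$. For $x,y\in\cB(\cH_v)$, the commutator $[x,\rho_v(y)]$ acts as $[x,y]\otimes1$ on the words consisting of $v$ and its neighbours in $\Gamma$. It vanishes on all other words, where the two actions involve different tensor factors.

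Let $A_v'$ be the commutant of $A_v$ in $\cB(\cH_v)$. By the above, $B:=\Cs(\rho_v(A_v')\mid v\in V)$ lies in $\AG'$. The vector $\Omega$ is separating for $\AG'$, so $B$ is the reduced graph product of the $A_v'$ with respect to the vector states of the $\xi_v$. Moreover, $x\mapsto\|x\Omega\|$ is a norm on the finite-dimensional space $z\AG'$. Hence $B$ has an $L^2$-bounded irreducible representation $\pi\colon B\to M_n$ that factors through $x\mapsto zx$.

The Fock space of $B$ contains $L^2(M_n,\delta_\pi)\cong\C^n\otimes\C^n$ as a subrepresentation. Compression to this subspace, followed by the normalised partial trace, is a unital completely positive extension of $\pi$. It sends the vacuum projection to the invertible matrix $\delta_\pi/n$. The vacuum projection is dominated by every $Q_u^\perp Q_v^\perp$. So Lemma~\ref{pair}, applied to $B$, shows that $\pi=\bigotimes_v\sigma_v'$ for $L^2$-bounded irreducible representations $\sigma_v'$ of $A_v'$. Put $q_v:=\wt(\sigma_v')^{-1}-1$. Comparing \eqref{wordbasis} with \eqref{basis} for $\pi$ gives
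\[
\cW_V(q)=\wt(\pi)^{-1}<\infty.
\]

Being $L^2$-bounded, $\sigma_v'$ is normal. Let $z_v\in A_v'$ be its central support. Then $z_v\cH_v=K_v\otimes\C^{r_v}$, where $A_v'$ acts by $\sigma_v'$ on the second factor and $A_v$ acts by an irreducible representation $\sigma_v$ on the first. The densities $\delta_{\sigma_v}$ and $\delta_{\sigma_v'}$ are the two marginals of $z_v\xi_v$, so $\wt(\sigma_v)=\wt(\sigma_v')$. It remains to show that $\sigma_v$ does not vanish on $A_v\cap\cK(\cH_v)$. For then $\kappa_v\ge\wt(\sigma_v)$, and (O2) follows.

Suppose that it does vanish, and put $\eta:=z_v\xi_v/\|z_v\xi_v\|$. By Glimm's lemma \cite[11.2.1]{Dix}, there is a weakly null net of unit vectors $\eta_i\in\cH_v$ whose vector states converge on $A_v$ to that of $\eta$. Define operators by $x\eta\mapsto x\eta_i$ on larger and larger finite-dimensional subspaces of $A_v\eta$, using linear lifts to $A_v$ and taking $i$ large. Extend them by zero. This yields a bounded net $U_j\in\cB(\cH_v)$ such that $U_j\to0$ weakly, $U_j^*U_j\to z_v$ weakly, and $[x,U_j]\to0$ strongly for $x\in A_v$.

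By the commutator formula above, $[x,\rho_v(U_j)]\to0$ strongly for all $x\in\AG$. For compact $k\in\AG$ and $\zeta\in\cH$ we conclude that
\[
\|\rho_v(z_v)k\zeta\|=\lim_j\|\rho_v(U_j)k\zeta\|=\lim_j\|k\rho_v(U_j)\zeta\|=0.
\]
Thus $\rho_v(z_v)z=0$, which contradicts $\pi(\rho_v(z_v))=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{simplicity}]
The ideal $\AG\cap\cK(\cH)$ is proper, because $\cH$ is infinite-dimensional. So, by Propositions~\ref{O1} and~\ref{O2}, each obstruction rules out simplicity.

In the elementary case, each vertex algebra is either $\C^2$, with $\theta_v=\kappa_v\ge1/2$, or $M_2$ with a pure state, with $\kappa_v=1$. If both are $\C^2$, then (O1) holds; otherwise (O2) holds.

Finally, assume that neither obstruction holds. Then $\AG$ is not elementary and contains no non-zero compact operator. By Proposition~\ref{quotient}, it has no non-zero proper ideal.
\end{proof}

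\section{Selflessness of graph product \texorpdfstring{\Cs}{C*}-algebras}\label{selfless}

\subsection{The non-tracial case}

\begin{theorem}\label{infinite}
If $\AG$ is simple and $\omega$ is not tracial, then $\AG$ is purely infinite.
\end{theorem}

\begin{proof}
Some $\omega_t$ is not tracial. After centring and scaling, we find $x\in A_t^\circ$ and $0<\lambda<1$ with $\|x\Omega\|\le\lambda$ and $\|x^*\Omega\|=1$. Choose $t'$ free from $t$ and a self-adjoint $x'\in A_{t'}^\circ$ with $\|x'\Omega\|=1$. Put $y:=xx'$ and $Q:=Q_t\le Q_{t'}^\perp$.

By \eqref{create}, we have $yQ=QyQ$ and $\|yQ\|\le\lambda$, and $y^*$ is isometric on $Q^\perp\cH$. Lemma~\ref{averaging} with $N=1$ shows that $y^\ell y^{*\ell}$ converges to a non-zero positive element $c\in\AG$. By simplicity, $\sum_{j=1}^ne_jce_j^*=1$ for some $e_j\in\AG$.

Let $d\in\AG$ be positive and non-zero. By Theorem~\ref{simplicity} and simplicity, $\AG$ is not elementary and $d$ is not compact. Choose $x_1,\dots,x_n$ as in Proposition~\ref{excision}, and put
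\[
g_\ell:=\sum_jx_jy^{*\ell}e_j^*\in\AG,\qquad g_\ell':=\sum_jx_jQ^\perp y^{*\ell}e_j^*.
\]
These sequences are bounded. Since $\|y^\ell Q\|\le\lambda^\ell$, we have $\|g_\ell-g_\ell'\|\to0$ and
\[
(g_\ell')^*dg_\ell'\ge\sum_je_jy^\ell Q^\perp y^{*\ell}e_j^*\longrightarrow\sum_je_jce_j^*=1.
\]
Hence $g_\ell^*dg_\ell$ is invertible for large $\ell$. As $\AG\neq\C$, it is purely infinite.
\end{proof}

\subsection{The tracial case}
Assume that $\tau:=\omega$ is tracial and that $\AG$ is not elementary. We use $a,z_0,z_1$ from Section~\ref{walks}, and put $P:=Q_s$. By traciality, the adjoint of a normalised walk operator is normalised.

Let $m$ be a normalised walk operator from $s$ to a vertex free from $s$. By \eqref{create}, $m$ maps $P\cH$ isometrically into itself, and $m^*$ maps $P^\perp\cH$ isometrically into itself. In particular,
\begin{equation}\label{corner}
P^\perp mYm^*P^\perp=P^\perp\qquad\text{whenever }P^\perp YP^\perp=P^\perp.
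\end{equation}
Also, $z_0$ and $z_1$ are block upper triangular with respect to $P$, with contractive diagonal entries. Multiplying out gives
\begin{equation}\label{linear}
\|z_w\|\le1+|w|\max(\|z_0\|,\|z_1\|).
\end{equation}

The partial isometries $z_0P$ and $z_1P$ have orthogonal ranges. So Lemma~\ref{averaging} applies with $Q=P$, $y_i=z_i/\sqrt2$ and $\lambda=1/\sqrt2$. Let $c$ be the resulting limit, and let $J$ be the ideal of $\AG$ that it generates. Since $P^\perp cP^\perp=P^\perp$, the operator $c$ is not compact. Write $\tau_n:=\Tr\otimes\tau$ on $M_n(\AG)$.

\begin{proposition}\label{toeplitz}
For every $e\in M_n(J)_+$ there are an ultrafilter $\cU$ and $T\in M_n(\cB(\cH))^\cU$ such that
\[
T+T^*\in M_n(\AG)^\cU,\qquad T^*dT=\tau_n(de)\,e\quad\text{for all }d\in M_n(\AG).
\]
If $n=1$, we can also arrange that $\omega^\cU(d^*TT^*d)=0$ for all $d\in\AG$.
\end{proposition}

\begin{proof}
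Fix $0<\varepsilon<1$ and a finite set $F\subseteq M_n(\Aalg)$ containing $1$. Choose columns $e_1,\dots,e_k\in M_{n,1}(\Aalg)$ with $\|e-\sum_je_jce_j^*\|<\varepsilon$. For $\ell\ge1$, put
\[
\Lambda:=\{1,\dots,k\}\times\{0,1\}^\ell,\qquad g_{(j,w)}:=2^{-\ell/2}e_jz_w.
\]
There are a finite set $S$ and a constant $R_0$, both independent of $\ell$, with the following property. For $R:=R_0+4\ell$, $d\in F$ and $\alpha,\beta\in\Lambda$, the element $g_\alpha^*dg_\beta$ and the entries of $g_\alpha^*d$ lie in $\mathbf A_S^{\le R}$.

Apply Lemma~\ref{markers} with $t=t_0$ to obtain walk operators $m_{\alpha\beta}$ indexed by $\Lambda\times\Lambda$. Let $m$ denote the first of them. Since $\log\#\Lambda=O(\ell)$, the estimate \eqref{linear} gives $\max_{\alpha,\beta}\|m_{\alpha\beta}\|=O(\ell)$.

Put $\tilde a:=PaP^\perp+\frac12PaP$. As $P^\perp aP^\perp=0$, we have
\[
\tilde a=P\tilde a,\qquad\tilde a+\tilde a^*=a,\qquad P^\perp\tilde a^*\tilde aP^\perp=P^\perp a^2P^\perp=P^\perp.
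\]
For $\alpha\in\Lambda$, define
\[
e_\alpha':=\sum_\beta g_\beta m_{\beta\alpha}\,\tilde a^*\tilde a\,m_{\beta\alpha}^*g_\beta^*,\qquad e':=\sum_\beta g_\beta mm^*g_\beta^*.
\]
By \eqref{corner}, the estimate in Lemma~\ref{averaging} applies to the operators $m_{\beta\alpha}\tilde a^*\tilde am_{\beta\alpha}^*-1$ and $mm^*-1$, whose norms are $O(\ell^2)$. So $e'$ and all the $e_\alpha'$ differ from $\sum_je_j\Psi^\ell(1)e_j^*$ by $O(\ell^22^{-\ell/2})$, uniformly in $\alpha$. Fix $\ell$ so large that they are all within $\varepsilon$ of $e$, and put
\[
T_{F,\varepsilon}:=\sum_{\alpha,\beta\in\Lambda}g_\alpha m_{\alpha\beta}\,\tilde a\,m_{\beta\alpha}^*g_\beta^*.
\]
Interchanging $\alpha$ and $\beta$ in the adjoint shows that
\[
T_{F,\varepsilon}+T_{F,\varepsilon}^*=\sum_{\alpha,\beta}g_\alpha m_{\alpha\beta}\,a\,m_{\beta\alpha}^*g_\beta^*\in M_n(\AG).
\]

Let $d\in F$, and consider the positive functionals $\varphi_\alpha(x):=\tau(m^*g_\alpha^*xg_\alpha m)$. Since $P\le Q_{t_0}^\perp$, Lemma~\ref{markers} gives
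\[
Pm_{\alpha\beta}^*\,g_\alpha^*dg_{\alpha'}\,m_{\alpha'\beta'}P=\delta_{\alpha\alpha'}\delta_{\beta\beta'}\varphi_\alpha(d)P.
\]
Therefore $T_{F,\varepsilon}^*dT_{F,\varepsilon}=\sum_\alpha\varphi_\alpha(d)e_\alpha'$. By traciality, $\sum_\alpha\varphi_\alpha(d)=\tau_n(de')$. By positivity, $\sum_\alpha|\varphi_\alpha(d)|\le\|d\|\tau_n(e')$. Together these yield
\[
\|T_{F,\varepsilon}^*dT_{F,\varepsilon}-\tau_n(de)e\|\le n(2\|e\|+1)\,\varepsilon\,\|d\|.
\]
If $n=1$, then also $T_{F,\varepsilon}^*d\Omega=0$. Indeed, $g_\alpha^*d\Omega$ is supported on words of length at most $R$, whereas $m_{\alpha\beta}P\cH$ is supported on longer words.

The net $(T_{F,\varepsilon})$ is bounded because $1\in F$. Its class along a cofinal ultrafilter has the required properties for $d\in M_n(\Aalg)$, and hence for all $d$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) holds for every \Cs-probability space \cite{Rob25,Gould}. The equivalence (iii)$\Leftrightarrow$(iv) is Theorem~\ref{simplicity}.

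Assume (iii), so that $\AG$ is not elementary. If $\omega$ is not tracial, then (i) follows from Theorems~\ref{infinite} and~\ref{ozawa}(i). If $\omega$ is tracial, then $J=\AG$. Proposition~\ref{toeplitz} with $n=1$ and $e=1$ provides the operator required in Theorem~\ref{ozawa}(ii).

The last assertion follows from the inequality $\kappa_v\le\theta_v$ for faithful states.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A} and Corollary~\ref{B}]
Let $\Gamma$ have no edges. By \eqref{growth} and Pringsheim's theorem, $\cW_S(q)$ is finite if and only if $\sum_{v\in S}q_v/(1+q_v)<1$. Since $\theta_v<1$ for all $v$, condition (O1) is equivalent to $\sum_v(1-\theta_v)\le1$. Condition (O2) says that $V$ is finite and $\sum_v(1-\kappa_v)<1$. So Theorem~\ref{A} follows from Theorem~\ref{C}. Corollary~\ref{B} then follows from \cite[Theorem 3.1]{Rob25} and Theorem~\ref{infinite}.
\end{proof}

\subsection{Stable rank}
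For Theorem~\ref{D} we need a result of Fu and Lin (\cite[Theorem 1.1 and Section 5]{FL}; see also \cite{Lin}): a separable, simple, non-elementary \Cs-algebra, unital or not, has stable rank one if it has strict comparison and its densely defined $2$-quasitraces form a single non-zero ray. Our comparison argument is in the spirit of \cite{DR}.

\begin{proof}[Proof of Theorem~\ref{D}]
The trace $\tau$ is faithful. So $\AG$ is an inductive limit of graph products of non-trivial separable subalgebras, over finite subgraphs with connected complement. We may thus assume that $\AG$ is separable. The elementary case is $\C^2\star\C^2$, which is covered by \cite{Dy}, so we exclude it.

We show that $J$ has strict comparison with respect to $\tau$. Let $x,y\in M_n(J)_+$ satisfy $d_\tau(x)<d_\tau(y)$, where $d_\tau(x):=\lim_k\tau_n(x^{1/k})$. After doubling $n$, we may assume that $x=pxp$ and $y=p^\perp yp^\perp$ for a scalar projection $p$. Let $\varepsilon>0$ and put $x_0:=(x-\varepsilon)_+^{1/2}$. Functional calculus gives positive contractions $x'\in\Cs(x)$ and $y',y''\in\Cs(y)$ with
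\[
x'x_0=x_0,\qquad y''y'=y',\qquad\tau_n(x')<\tau_n(y').
\]
Let $T$ be given by Proposition~\ref{toeplitz} for $e:=x'+y'$. Then $|y''Tx_0|^2=\tau_n(y')x_0^2$. Also $\|pT\|^2\le\tau_n(x')$, so $|y''T^*x_0|^2\le\tau_n(x')x_0^2$. By the triangle inequality on vectors, the element $g:=y''(T+T^*)x_0$ of $M_n(\AG)^\cU$ satisfies
\[
g^*g\ge\big(\tau_n(y')^{1/2}-\tau_n(x')^{1/2}\big)^2(x-\varepsilon)_+.
\]
Hence $(x-\varepsilon)_+$ is Cuntz subequivalent to $y$ in the ultrapower. It is then so in $M_n(\AG)$, and in the ideal $M_n(J)$. Since $\varepsilon$ was arbitrary, $x\precsim y$.

Apply this to direct sums of copies of non-zero elements. As $\tau$ is faithful, it follows that $J$ is simple and that all its densely defined $2$-quasitraces are multiples of $\tau$. So $J$ has stable rank one, either because it is an elementary \Cs-algebra or by the result of Fu and Lin.

If $J\ne\AG$, then $\AG/J$ is an AF algebra by Proposition~\ref{quotient}, since $c$ is not compact. Its invertible elements are therefore dense, and they lift to invertible elements of $\AG$. Given $x\in\AG$, perturb it so that its image is invertible, and lift this image to an invertible $g$. Then $g^{-1}x\in1+J$ is a limit of invertible elements, and so is $x$.
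\end{proof}

\begin{example}\leavevmode
\begin{enumerate}[leftmargin=*,label=\textup{(\arabic*)}]
\item A centred unitary in the centraliser of $\omega$ forces $\theta,\kappa\le1/2$. Indeed, densities of rank at least two give weight at most $1/4$, and in rank one the bound follows from Bessel's inequality. In the same way, two orthogonal such unitaries force $\theta,\kappa\le1/3$. A Haar unitary in the centraliser forces $\theta=\kappa=0$. Moreover, $W$ has exponential growth when $\#V\ge3$. So our results contain both main theorems of \cite{FKOP}, and the complete selflessness of the free products with a Haar unitary in \cite{KP}.
\item Let $\mu,\nu$ be Radon probability measures with full support on compact spaces $X,Y$, each having at least two points. Then $(C(X),\mu)\star(C(Y),\nu)$ is completely selfless if and only if $\mu(\{x\})+\nu(\{y\})<1$ for all $x\in X$ and $y\in Y$. Both measures may be purely atomic.
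\item The Hecke \Cs-algebra of an irreducible right-angled Coxeter system of rank at least two is a graph product of copies of $\C^2$. It is therefore completely selfless exactly when it is simple, and it always has stable rank one. In finite rank, condition (iv) of Theorem~\ref{C} recovers the simplicity criterion of \cite{Kl23}.
\item The free product of $(M_2,\mathrm{tr})$ and $M_2$ with a pure state has $\theta_1+\theta_2=1/4$ and $\kappa_1+\kappa_2=5/4$. Thus the second condition in Theorem~\ref{A}(iv) cannot be dropped for non-faithful states.
\end{enumerate}
\end{example}

\end{document}
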